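\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{example}[proposition]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\OC}{\mathrm{OC}}
\newcommand{\CO}{\mathrm{CO}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\hT}{\widehat{T}}

\begin{document}

\title[Free rational curves and the monotone wrapped category]{Free rational curves, symplectic cohomology and the monotone wrapped Fukaya category}
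\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $SH^*(E)\neq 0$ for every monotone negative line bundle $E$ over every Fano manifold. Ritter and Smith had shown this for toric bases. The main step is a positivity theorem: the quantum period of any Fano manifold has non-negative coefficients, bounded below in terms of free rational curves. It follows that quantum multiplication by $c_1$ always has a real eigenvalue at least as large as the Fano index, and that this eigenvalue can be taken to be the A-model conifold value, as conjectured by Galkin, Hu, Iritani, Ke, Li and Su.

For monotone toric manifolds conical at infinity, we show that the monotone torus with its critical holonomies split-generates the wrapped Fukaya category, with no Morse assumption on the superpotential. This proves a conjecture of Ritter and Smith. The string maps are isomorphisms, and the category vanishes only for $\C^n$.
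\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Preamble}
Let $E$ be a monotone symplectic manifold, convex at infinity. Ritter and Smith \cite{RS} constructed its wrapped Fukaya category $\cW(E)$, which has one summand $\cW_\lambda(E)$ for each eigenvalue $\lambda$ of $c_1(TE)$. They showed that a full subcategory split-generates $\cW_\lambda(E)$ if, on that subcategory, the map
$$
\OC:\HH_*(\cW_\lambda(E))\to SH^*(E)_\lambda
$$
hits an invertible element. Their main application concerns monotone negative line bundles $E\to B$ with $B$ \emph{toric}: then $SH^*(E)\neq 0$, and $E$ contains a Floer-essential monotone torus. They conjectured that this torus split-generates $\cW(E)$ \cite[Sec.12.4]{RS}.

Both the non-vanishing theorem and the generation statement come from the toric superpotential. The first needs the critical point found by Galkin \cite{Galkin}, and the second was known when the superpotential is Morse \cite{R16}. We remove the toric hypothesis from the first, and the Morse hypothesis from the second.

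\subsection{Negative line bundles over Fano manifolds}
A \emph{Fano manifold} $B$ is a smooth connected complex projective variety of positive dimension with $-K_B$ ample. Write $c_1(TB)=\lambda_BH$ with $H$ ample and primitive, and choose a K\"ahler form in the class $H$. The monotone negative line bundles over $B$ are those with $c_1(E)=-kH$ for an integer $0<k<\lambda_B$. They have monotonicity constant $\lambda_E=\lambda_B-k$.

\begin{theorem}\label{ThmLine}
For any monotone negative line bundle $E$ over any Fano manifold $B$,
$$SH^*(E)\neq 0.$$
More precisely, there is a real number $\kappa_B\geq\lambda_B$, defined in \eqref{EqKappa}, such that $\mu\,t^{1/\lambda_E}$ is an eigenvalue of $c_1(TE)$ on $SH^*(E)$ for every root $\mu$ of
\begin{equation}\label{EqMu}
\Big(\frac{\mu}{\lambda_E}\Big)^{\lambda_E}=(-k)^k\Big(\frac{\kappa_B}{\lambda_B}\Big)^{\lambda_B}.
\end{equation}
In particular $\dim SH^*(E)\geq\lambda_E$. Moreover, $\cW(E)$ is proper.
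\end{theorem}

Both inequalities are equalities for $\cO(-k)\to\P^m$. For toric $B$, relation \eqref{EqMu} is the one found in \cite[Sec.12.4]{RS} between critical values of superpotentials. Properness was proved there for $B=\P^m$.

\subsection{The quantum period}\label{SubIntroPeriod}
Let $n=\dim_\C B$. For an effective class $\beta$ of degree $m=c_1(\beta)\geq2$ put
$$
G_\beta=\int_{[\Mbar_{0,1}(B,\beta)]^{\vir}}\psi^{m-2}\,\ev^*[\mathrm{pt}],
\qquad\qquad G_m=\sum_{c_1(\beta)=m}G_\beta .
$$
The $G_m$ are the coefficients of the \emph{quantum period}. The \emph{A-model conifold value} of \cite{GHIKLS} is
\begin{equation}\label{EqKappa}
\kappa_B=\limsup_{m\to\infty}|m!\,G_m|^{1/m}.
\end{equation}
A non-constant morphism $u:\P^1\to B$ is \emph{free} if $u^*TB$ is globally generated. Let $m_B$ be the least degree of a free curve. It is a multiple of $\lambda_B$, and $m_B\geq 2$. Let
$$
0\to\cO_B\to\hT B\to TB\to0
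$$
be the extension with class $c_1(TB)\in H^1(B,\Omega^1_B)$.

\begin{theorem}\label{ThmPeriod}
Let $B$ be any Fano manifold.
\begin{enumerate}
\item $G_\beta\geq0$, and $G_\beta>0$ exactly when $\beta$ is represented by a free curve. If $u$ is such a curve and $u^*\hT B\cong\cO(b_0)\oplus\cdots\oplus\cO(b_n)$, then
$$\boxed{G_\beta\geq\frac{1}{b_0!\,b_1!\cdots b_n!}}$$
\item $\kappa_B$ is an eigenvalue of quantum multiplication by $c_1(TB)$ $($at $t=1)$, and $\kappa_B\geq m_B$.
\end{enumerate}
\end{theorem}

Both bounds are attained by $\P^n$. Part (2) proves \cite[Conjecture 1.3]{GHIKLS}, which was established there for Fano manifolds having a convenient Laurent polynomial mirror with non-negative coefficients. The positivity of $\kappa_B$ is listed as an expectation in \cite{LKH}. Even the existence of a non-zero eigenvalue appears as a conjecture in recent work of Jo and Kang \cite{JK}, who explain its consequences for the Hofer geometry of Fano manifolds.

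The proof of (1) expresses $G_\beta$ as an equivariant volume of an affine cone of based maps. For flag varieties this point of view is due to Braverman \cite{Braverman}, building on Givental's graph spaces \cite{Givental}. Mandel \cite{Mandel} interpreted $m!\,G_m$ as a naive count of curves, under hypotheses involving an anticanonical divisor. Our observation is that, on any Fano manifold, the singular curves have image of too small a dimension in that cone to contribute. No divisor or mirror is needed. The step from non-negative coefficients to an eigenvalue follows the idea of \cite{GHIKLS}, and the passage from $B$ to $E$ is parallel to the treatment of hypersurfaces in \cite{GI}.

\subsection{The generation criterion}
For tori, the hypothesis on $\OC$ can be replaced by one on the disc potential. We write $\CO^0_K:SH^*(E)\to HW^*(K,K)$ for the $0$-part of the closed-open map, and $1_K$ for the unit.

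\begin{theorem}\label{ThmTorus}
Let $E$ be monotone and convex at infinity. Let $L_p$ be a monotone Lagrangian torus $L\subset E$ with a holonomy $p\in H^1(L;\C^*)$ that is an isolated critical point of the disc potential, and let $\lambda=m_0(L_p)$. Then, on the full subcategory with the one object $L_p$, the map $\OC$ hits an idempotent $e_p\in SH^*(E)_\lambda$ with $\CO^0_{L_p}(e_p)=1_{L_p}\neq0$. For any object $K$ of $\cW_\lambda(E)$:
\begin{enumerate}
\item if $\CO^0_K(e_p)=1_K$, then $K$ is split-generated by $L_p$;
\item if $HW^*(L_p,K)=0$, then $\CO^0_K(e_p)=0$.
\end{enumerate}
\end{theorem}

For closed manifolds this is due to J.~Smith \cite{JS2}, following the automatic generation theorems of Ganatra \cite{Ganatra} and Sanda \cite{Sanda}. We follow their strategy of deducing generation from homological smoothness. Their arguments use Poincar\'e duality on quantum cohomology, which is missing for non-compact $E$. Lemma \ref{LemAlg} gets by with duality on $HF^*(L_p,L_p)$ alone.

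\subsection{Applications}
Let $E$ be a monotone toric manifold of complex dimension $n$ whose moment polyhedron is a cone outside a compact set. We call such $E$ \emph{conical toric} (see \ref{SubConical}). All monotone toric negative line bundles are of this form. Let $W$ be the superpotential and $L$ the monotone torus fibre.

\begin{theorem}\label{ThmToric}
Let $E$ be conical toric.
\begin{enumerate}
\item For every $\lambda$, the objects $L_p$ with $p\in\mathrm{Crit}(W)$ and $W(p)=\lambda$ split-generate $\cW_\lambda(E)$. The split-closed derived category is
$$
D^\pi\cW_\lambda(E)\simeq\prod_{p\in\mathrm{Crit}(W),\ W(p)=\lambda}\mathrm{MF}(\widehat{\cO}_p,W-\lambda),
$$
where $\widehat{\cO}_p$ is the completion of $\Lambda[z_1^{\pm1},\ldots,z_n^{\pm1}]$ at $p$.
\item $\OC:\HH_*(\cW_\lambda(E))\to SH^*(E)_\lambda$ and $\CO:SH^*(E)_\lambda\to\HH^*(\cW_\lambda(E))$ are isomorphisms.
\item If $E\neq\C^n$, then $W$ has a non-zero critical value. Hence $SH^*(E)\neq0$, the category $\cW(E)$ is non-trivial, and $L$ is non-displaceable.
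\end{enumerate}
\end{theorem}

For line bundles, (1) is the conjecture of Ritter and Smith and (3) is their theorem. Generation for closed toric manifolds is due to Evans--Lekili \cite{EL} in the monotone case and to \cite{AFOOO} in general.

\begin{example}
Blow up $\C^3$ at the origin, and then along a coordinate line of the exceptional plane. With its monotone form this is conical toric, with
$W=t(z_1+z_2+z_3+z_1z_2z_3+z_1^2z_2z_3)$. It has two compact toric divisors, so it is not a toric negative line bundle.
\end{example}

\subsection{Remarks and conventions}
We work over the Novikov field $\Lambda$ with ground field $\C$ and variable $t$. Categories are $\Z/2$-graded and include local systems, as in \cite{RS}.

\smallskip
\noindent\textbf{Remark.} \emph{For non-toric $B$ we do not construct any Lagrangian in $E$, so we do not prove that $\cW(E)$ is non-trivial in that generality. The non-vanishing in Theorem \ref{ThmLine} rests on the existence of free rational curves, and we do not prove it for non-K\"ahler monotone bases.}

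\section{The quantum period}\label{SecPeriod}

\subsection{Based maps}
Fix an effective class $\beta$ with $m=c_1(\beta)\geq2$. Embed $B\subset\P^N$ by a very ample multiple $-\ell K_B$, and put $d=\ell m$. Choose a very general point $x\in B$ and a lift $\hat x\in\C^{N+1}$. Every rational curve through $x$ is free \cite[Theorem II.3.11]{Kollar}.

A point of the graph space $\Mbar_{0,0}(\P^1\times B,(1,\beta))$ consists of a \emph{main component} $u_0:\P^1\to B$ of degree $m_0$, with trees of rational curves attached at distinct points $w_1,\ldots,w_j\in\P^1$. The trees have degrees $m_i\geq1$, and $m_0+m_1+\cdots+m_j=m$. On the open substack where no $w_i$ equals $0$, evaluation at $0$ is a morphism to $B$. Let $U$ be its fibre over $x$. Gysin pull-back gives a virtual class $[U]^{\vir}$ of dimension $m$.

Let $V$ be the space of polynomials
$$
F(w)=\hat x+F_1w+\cdots+F_dw^d,\qquad F_i\in\C^{N+1}.
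$$
We view it as a vector space with origin $F=\hat x$. The group $\C^*$ acts on $U$ and $V$ by rescaling $w$, so that $F_i$ has weight $i$. Write $\hbar$ for the equivariant class of the weight one representation. There is an equivariant morphism
\begin{equation}\label{EqPhi}
\varphi:U\to V,\qquad \varphi(u_0;\text{trees})=F^{u_0}(w)\prod_{i=1}^j(1-w/w_i)^{\ell m_i},
\end{equation}
where $F^{u_0}$ is the polynomial of degree $\leq\ell m_0$ which represents $u_0$ and has $F^{u_0}(0)=\hat x$. Indeed, Givental's morphism from the graph space to $\P(H^0(\P^1,\cO(d))^{N+1})$ is given by this formula \cite{Givental}, \cite[Lemma 2.6]{LLY}, and $U$ is the full preimage of the locally closed subset $V$. In particular $\varphi$ is \emph{proper}.

The fixed locus of $U$ consists of the maps with $u_0\equiv x$ and a single tree, attached at $\infty$. It is the fibre over $x$ of $\ev:\Mbar_{0,1}(B,\beta)\to B$. Its virtual normal bundle has Euler class $\hbar(\hbar-\psi)$, the two factors corresponding to moving and to smoothing the node \cite{Givental}. Apply virtual localization \cite{GP} and push forward by $\varphi$. This gives
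\begin{equation}\label{EqLoc}
\varphi_*[U]^{\vir}=G_\beta\,\hbar^{-m}\,[\mathrm{origin}]\quad\textrm{ in }A^{\C^*}_*(V)_{\mathbb{Q}}[\hbar^{-1}].
\end{equation}

\subsection{The boundary does not contribute}
Let $U^\circ\subset U$ be the open set with no trees. All of its points are free curves, so $H^1(u^*TB(-1))=0$ and $h^0(u^*TB(-1))=m$. Thus $U^\circ$ is a smooth scheme of dimension $m$, possibly empty, on which $[U]^{\vir}$ restricts to the fundamental class. It is the preimage of the open set of base-point-free polynomials, and $\varphi$ embeds it.

\begin{lemma}\label{LemBoundary}
$\dim\varphi(U\setminus U^\circ)<m$.
\end{lemma}
\begin{proof}
Let $Z\subset B$ be the union of all rational curves of anticanonical degree $1$. It is closed, being the image of finitely many spaces $\Mbar_{0,1}(B,\beta')$. Free curves have degree at least $2$, so $x\notin Z$.

There are finitely many possibilities for $(m_0,\ldots,m_j)$; fix one with $j\geq1$. By \eqref{EqPhi}, the image of a stable map of this type depends only on $u_0$ and $w_1,\ldots,w_j$. The map $u_0$ sends $0$ to $x$, so it is constant or free, and it varies in a family of dimension at most $m_0$. If $m_i=1$ then $w_i$ lies in $u_0^{-1}(Z)$. This set is finite, because it is closed and does not contain $0$. So the image has dimension at most
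$$
m_0+\#\{i\geq1:m_i\geq2\}\;\leq\;m_0+\tfrac12(m-m_0)\;<\;m.\qedhere
$$
\end{proof}

Let $Y_1,\ldots,Y_a\subset V$ be the closures of the components of $\varphi(U^\circ)$. They are $\C^*$-invariant. The closed set $\varphi(U)$ has dimension at most $m$. By Lemma \ref{LemBoundary}, its equivariant Chow group in dimension $m$ is freely generated by the $[Y_i]$. Restricting to $\varphi(U^\circ)$ determines the coefficients of $\varphi_*[U]^{\vir}$, so
\begin{equation}\label{EqPush}
\boxed{\varphi_*[U]^{\vir}=[Y_1]+\cdots+[Y_a]}
\end{equation}

\subsection{Equivariant multiplicities}
Let $Y\subset V$ be an invariant subvariety of dimension $m$. Grade its coordinate ring by giving the entries of $F_i$ degree $i$, and let $h_Y(q)$ be the Hilbert series. We recall the standard formula
\begin{equation}\label{EqMult}
[Y]=e(Y)\,\hbar^{-m}[\mathrm{origin}],\qquad e(Y)=\lim_{q\to1^-}(1-q)^mh_Y(q).
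\end{equation}
To see it, degenerate the ideal of $Y$ to a monomial ideal. This changes neither $[Y]$ nor $h_Y$. Both sides are additive over the $m$-dimensional components, counted with multiplicity. For a coordinate subspace, both coefficients are the reciprocal of the product of the weights.

Suppose that $m$ of the coordinates of $V$, of weights $\nu_1,\ldots,\nu_m$, are algebraically independent on $Y$. Then $h_Y(q)\geq\prod(1-q^{\nu_i})^{-1}$ for $0<q<1$, so
\begin{equation}\label{EqWeights}
e(Y)\geq(\nu_1\cdots\nu_m)^{-1}.
\end{equation}
Such coordinates always exist, so $e(Y)>0$. Combining \eqref{EqLoc}, \eqref{EqPush} and \eqref{EqMult},
\begin{equation}\label{EqSum}
G_\beta=e(Y_1)+\cdots+e(Y_a).
\end{equation}

\subsection{Proof of Theorem \ref{ThmPeriod}(1)}
By \eqref{EqSum}, $G_\beta\geq0$, and $G_\beta=0$ if $\beta$ has no free representative.

Suppose $u$ is free of class $\beta$, with $u^*\hT B\cong\bigoplus\cO(b_i)$. Then $b_i\geq0$, as $u^*\hT B$ is an extension of nef bundles, and $\sum b_i=m$. Evaluation at $0$ is a smooth morphism near $u$. So a small deformation $u'$ of $u$ sends $0$ to a very general point, which we take as $x$. By semicontinuity we may assume that for all $j\geq0$,
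$$
h^0\big(u'^*\hT B(-1-j)\big)\leq h^0\big(u^*\hT B(-1-j)\big)=\textstyle\sum_i\max(b_i-j,0).
$$
Let $Y$ be the component containing $F=\varphi(u')$, which is a smooth point of $Y$.

The preimage of $TB$ under the Euler surjection $\cO(1)^{N+1}\to T\P^N$ is a subbundle of $\cO(1)^{N+1}|_B$. Its extension class is a non-zero multiple of $c_1(TB)$, so it is isomorphic to $\hT B$. Linearizing the equations of $B$ identifies $T_FY\subset V$ with the $m$-dimensional space of sections of $u'^*\hT B\subset\cO(d)^{N+1}$ which vanish at $0$.

The coordinates of weight $\leq j$ all vanish on such a section exactly when it vanishes to order at least $j+1$. Their differentials therefore span a subspace of $T_F^*Y$ of dimension
$$
m-h^0\big(u'^*\hT B(-1-j)\big)\;\geq\;\textstyle\sum_i\min(b_i,j).
$$
Select a basis of $T_F^*Y$ from the coordinate differentials, going through them in order of increasing weight. For every $j$, at least $\sum_i\min(b_i,j)$ of the selected coordinates have weight $\leq j$. That is exactly the number of entries $\leq j$ in the list
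$$1,2,\ldots,b_0,\quad 1,2,\ldots,b_1,\quad\ldots,\quad 1,2,\ldots,b_n.$$
Hence the product of the selected weights is at most $\prod b_i!$. Functions with independent differentials at a smooth point are algebraically independent, so \eqref{EqWeights} and \eqref{EqSum} give the bound. \qed

\begin{corollary}\label{CorGrowth}
$\kappa_B\geq m_B$.
\end{corollary}
\begin{proof}
Put $m=m_B$. Fano manifolds are uniruled, so free curves exist. A general free curve $u$ of minimal degree has
$$u^*TB\cong\cO(2)\oplus\cO(1)^{m-2}\oplus\cO^{n+1-m}$$
by \cite[Corollary IV.2.9]{Kollar}, and the first summand is the image of $T\P^1$. On that summand the extension class of $u^*\hT B$ is $u^*c_1(TB)\neq0$. Thus $u^*\hT B\cong\cO(1)^m\oplus\cO^{n+1-m}$.

Apply Theorem \ref{ThmPeriod}(1) to a $j$-fold cover of $u$. Since all other classes contribute non-negatively, $G_{jm}\geq(j!)^{-m}$. Finally $\big((jm)!/(j!)^m\big)^{1/jm}\to m$ as $j\to\infty$.
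\end{proof}

\noindent\textbf{Remark.} \emph{In the same way, $\kappa_B\geq n+1$ whenever $u^*\hT B$ is semistable for some free curve $u$.}

\section{The eigenvalues of the first Chern class}\label{SecEigen}

Throughout this section $r=\lambda_B$ and $s=\lambda_E=r-k$. We set $t=1$; the powers of $t$ can be restored from the grading.

\subsection{The invariants of $E$}
Every compact curve in $E$ lies in the zero section. So for $\beta\neq0$ the stable maps to $E$ are the stable maps $f$ to $B$, and the virtual class is multiplied by the Euler class of the bundle with fibre $H^1(f^*E)$.

These are also the invariants of the projective completion of $E$, in the classes coming from the zero section. Indeed the divisor at infinity has ample normal bundle, so curves in those classes avoid it. Consequently the string, divisor and topological recursion relations hold for $E$. By the comparison of algebraic and symplectic invariants \cite{LT}, the resulting quantum product on $H^*(E)\cong H^*(B)$ is the one used in \cite{R14,RS}.

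Let $\gamma\in H^{2n}(B)\cong H^{2n}(E)$ be the point class of $B$.

\begin{lemma}\label{LemTwist}
If $\beta$ is effective and $H\cdot\beta=d>0$, then
$$\langle\tau_{sd-1}\gamma\rangle^E_\beta=(-1)^{kd-1}(kd-1)!\;G_\beta.$$
\end{lemma}
\begin{proof}
Let $\nu$ be the equivariant parameter for rotation of the fibres, and let $\mathbf{e}$ be the equivariant Euler class of the bundle with fibre $H^1(f^*E)$. Put
$$
J_\beta=\ev_*\frac{[\Mbar_{0,1}(B,\beta)]^{\vir}}{\hbar(\hbar-\psi)},\qquad
\widetilde J_\beta=\ev_*\frac{\mathbf{e}\cap[\Mbar_{0,1}(B,\beta)]^{\vir}}{\hbar(\hbar-\psi)}.
$$
The small $J$-function of the theory twisted by the inverse Euler class of $E$ has coefficients $(\nu-kH)\widetilde J_\beta$. We use the hypergeometric theorem of \cite{CG}, in the form \cite[Theorem 4.8]{CCIT}. It says that the series with coefficients
$$
I_\beta=J_\beta\prod_{j=0}^{kd-1}(\nu-kH-j\hbar)
$$
lies on the Lagrangian cone of the twisted theory. It therefore equals the twisted $J$-function if $I_\beta=O(\hbar^{-2})$ for all $\beta\neq0$.

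For degree reasons $J_\beta=O(\hbar^{-rd})$, so $I_\beta=O(\hbar^{-sd-1})$, and the condition holds because $s\geq1$. Cancel the non-zero-divisor $\nu-kH$, set $\nu=0$, and take components in $H^0(B)$. The component of $J_\beta$ is $G_\beta\hbar^{-rd}$, and that of $\widetilde J_\beta$ is $\langle\tau_{sd-1}\gamma\rangle^E_\beta\,\hbar^{-sd-1}$. The claim follows.
\end{proof}

\subsection{A differential equation}
Let $X$ be $B$ or $E$, and put $\epsilon=\dim_\C X-n\in\{0,1\}$. On $H^{\mathrm{even}}(X;\C)$, let $C$ be quantum multiplication by $c_1=c_1(TX)$, and let $D$ act on $H^{2p}$ by the scalar $p+1-\epsilon\geq0$. For $j\geq0$ define linear forms
$$
y_j(a)=\sum_{\beta\neq0}\langle\tau_j\gamma,a\rangle^X_\beta,\qquad\textrm{and put}\qquad f_X(z)=\sum_{j\geq0}j!\,y_j(1)\,z^j.
$$
For $a\in H^{2p}$, the dimension constraint is $c_1(\beta)=j+p+1-\epsilon$, so each sum is finite.

\begin{lemma}\label{LemODE}
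The series $f_X$ has positive radius of convergence. If $z_0$ is a singular point of $f_X$ on its circle of convergence, then $1/z_0$ is an eigenvalue of $C$.
\end{lemma}
\begin{proof}
For $j\geq1$ we compute $\sum_\beta\langle\tau_j\gamma,c_1,a\rangle_\beta$ in two ways. Since $c_1\cup\gamma=0$, the divisor equation gives $y_j((j+D)a)$. Topological recursion gives $y_{j-1}(Ca)$. Writing the $y_j$ as row vectors,
$$
y_j\,(j+D)=y_{j-1}\,C.
$$
Take a Hermitian norm for which $D$ is self-adjoint. Then $\|j!\,y_j\|\leq\|C\|\cdot\|(j-1)!\,y_{j-1}\|$, so $\mathbf{y}(z)=\sum j!\,y_jz^j$ converges near $0$. The recursion becomes
$$
\boxed{z\,\mathbf{y}'(z)\,(1-zC)=\mathbf{y}(z)\,(zC-D)+y_0D}
$$
This linear equation is singular only at $0$ and at the reciprocals of the non-zero eigenvalues of $C$.

Suppose $z_0$ is not one of these finitely many points. Continue $\mathbf{y}$ along a path in $\{|z|<|z_0|\}$ which avoids them, into a small disc around $z_0$. Then $\mathbf{y}$ extends over that disc. Its value on $1\in H^0(X)$ agrees with $f_X$ along the path, so $f_X$ extends past $z_0$, a contradiction.
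\end{proof}

\subsection{Proof of Theorem \ref{ThmPeriod}(2)}
By the string equation, $f_B(z)=\sum_{j\geq1}j!\,G_{j+1}z^j$. Its radius of convergence is $1/\kappa_B$. This is positive by Lemma \ref{LemODE} and finite by Corollary \ref{CorGrowth}. The coefficients are non-negative, so by Pringsheim's theorem $1/\kappa_B$ is a singular point. Now apply Lemma \ref{LemODE}. \qed

\subsection{Proof of Theorem \ref{ThmLine}}
By the string equation and Lemma \ref{LemTwist},
$$
f_E(z)=-g\big((-1)^kz^s\big),\qquad g(v)=\sum_{d\geq1}(sd)!\,(kd-1)!\,G_{rd}\;v^d .
$$
The coefficients of $g$ are non-negative, and $G_m=0$ unless $r$ divides $m$. By Stirling's formula, $g$ has radius of convergence
$$v_0=\frac{r^r}{s^s\,k^k\,\kappa_B^{\,r}}\in(0,\infty),$$
and $v_0$ is a singular point by Pringsheim's theorem. So $f_E$ is singular at each of the $s$ solutions of $(-1)^kz^s=v_0$. Their reciprocals are the roots of \eqref{EqMu}. By Lemma \ref{LemODE}, they are eigenvalues of $c_1(TE)$ on $QH^*(E)$.

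Ritter \cite{R14} proved that for a monotone negative line bundle over any closed monotone base, the contractible part of symplectic cohomology is
\begin{equation}\label{EqRitter}
QH^*(E)/QH^*(E)_0,
\end{equation}
where $QH^*(E)_0$ is the generalized $0$-eigenspace of $c_1(TE)$. Our $s$ eigenvalues are distinct and non-zero, so they survive in $SH^*(E)$. We have $\kappa_B\geq m_B\geq\lambda_B$ by Corollary \ref{CorGrowth}. Properness is the next proposition. \qed

\begin{proposition}
Let $E$ be a monotone negative line bundle over any closed monotone symplectic manifold. Then $\cW_0(E)$ is cohomologically zero, and for $\lambda\neq0$ all objects of $\cW_\lambda(E)$ are closed. In particular $\cW(E)$ is proper.
\end{proposition}
\begin{proof}
By \eqref{EqRitter}, $c_1(TE)$ is invertible in $SH^*(E)$. The unital algebra map $\CO^0_K$ sends it to $m_0(K)\,1_K$ \cite[Sec.9.2]{RS}. So $1_K=0$ when $m_0(K)=0$.

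If $K$ is non-compact, compute $m_0(K)$ using a point of $K$ far out in the conical end. By the integrated maximum principle \cite[Lemma 7.2]{AS}, no non-constant holomorphic disc bounding $K$ passes through that point, so $m_0(K)=0$. Finally $HW^*=HF^*$ for closed Lagrangians \cite[Lemma 5.1]{RS}, and this is finite-dimensional.
\end{proof}

\section{The generation criterion for tori}\label{SecGen}

\subsection{Floer-theoretic input}\label{SubInput}
Let $E$ be monotone and convex at infinity. We use the following results.
\begin{enumerate}
\item[(W1)] \cite[Sec.8--9]{RS}. The map $\CO$ is a unital algebra homomorphism, and $\OC(\CO(a)\cap b)=a\cdot\OC(b)$. On $\cW_\lambda(E)$, the map $\OC$ lands in $SH^*(E)_\lambda$. For objects $K$ of that category, $\CO^0_K(c_1(TE))=\lambda\,1_K$, so $\CO^0_K$ kills $SH^*(E)_{\lambda'}$ for $\lambda'\neq\lambda$.
\item[(W2)] \cite[Sec.5.1, Sec.7]{RS}. On closed Lagrangians, the wrapped and compact Fukaya categories are quasi-isomorphic.
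\item[(W3)] \cite[Sec.10--11]{RS}, after \cite{Abouzaid}. Let $\mathcal S\subset\cW_\lambda(E)$ be a full subcategory, and let $K$ be an object of $\cW_\lambda(E)$ with Yoneda $\mathcal S$-modules $\mathcal L,\mathcal R$. The coproduct is a bimodule map $\Delta_K$ from the diagonal to $\mathcal L\otimes\mathcal R$. Up to a global sign, $\CO^0_K\circ\OC$ equals the composite
$$
\HH_*(\mathcal S)\xrightarrow{\ \HH_*(\Delta_K)\ }H^*(\mathcal R\otimes_{\mathcal S}\mathcal L)\xrightarrow{\ \mu\ }HW^*(K,K).
$$
If this hits $1_K$, then $\mathcal S$ split-generates $K$.
\end{enumerate}

Let $L_p$ be as in Theorem \ref{ThmTorus}, with disc potential $W_L$. By (W2) and a theorem of J.~Smith \cite{JS1} (see also \cite[Sec.3.1]{JS2}), $CW^*(L_p,L_p)$ is quasi-isomorphic to the endomorphism dg-algebra $A_p$ of the stabilized residue field in $\mathrm{MF}(\widehat{\cO}_p,W_L-\lambda)$. That theorem involves only the Floer theory of $L$ with itself, which the maximum principle confines to a compact set. Since $L$ is monotone, passing from $\C$ to $\Lambda$ merely rescales the operations.

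For a dg-algebra $A$ write $A^e=A\otimes A^{\mathrm{op}}$ and $A^!=R\mathrm{Hom}_{A^e}(A,A\otimes A)$. The Hom is taken using the outer bimodule structure on $A\otimes A$, and the inner structure makes $A^!$ a bimodule. As $p$ is an isolated critical point, Dyckerhoff \cite[Theorem 4.1 and Sec.5--7]{Dyckerhoff} gives:
\begin{enumerate}
\item[(M1)] The stabilized residue field split-generates $\mathrm{MF}(\widehat{\cO}_p,W_L-\lambda)$, and $H^*(A_p)$ is non-zero and finite-dimensional.
\item[(M2)] $A_p$ is a perfect $A_p^e$-module, and $A_p^!$ is quasi-isomorphic as a bimodule to a shift of $A_p$.
\item[(M3)] The dimensions of $\HH_*(A_p)$ and $\HH^*(A_p)$ both equal the Milnor number of $W_L$ at $p$.
\end{enumerate}

\subsection{An algebraic lemma}
A class $\xi\in H^*(A^!)$ is a derived bimodule map $A\to A\otimes A$. It has a value $\xi(1)\in H^*(A)\otimes H^*(A)$, and it induces
$$
\xi_*:\HH_*(A)\to\HH_*(A,A\otimes A)\cong H^*(A).
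$$

\begin{lemma}\label{LemAlg}
Let $A$ be a $\Z/2$-graded dg-algebra with finite-dimensional cohomology which satisfies {\rm(M2)}. Let $\Delta\in H^*(A^!)$ be a homogeneous class such that the tensor $\Delta(1)$ is non-degenerate. Then $\Delta_*$ hits an invertible element of $H^*(A)$.
\end{lemma}
\begin{proof}
Since $A$ is a perfect bimodule, the biduality map
$$
A\otimes^{L}_{A^e}A\to R\mathrm{Hom}_{A^e}(A^!,A)
$$
is a quasi-isomorphism. On cohomology it sends $b\in\HH_*(A)$ to a bimodule map inducing $\xi\mapsto\xi_*b$. Choose $b$ corresponding to a quasi-isomorphism between $A^!$ and a shift of $A$. Then $\xi\mapsto\xi_*b$ is an isomorphism of $H^*(A)$-bimodules $H^*(A^!)\to H^*(A)$, up to shift.

Let $\xi_0$ be the preimage of $1$, and put $\delta=\Delta_*b$. Then $\Delta=\pm\,\delta\cdot\xi_0$. For the inner structure, left multiplication by $\delta$ acts on the second tensor factor. Hence
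$$
\Delta(1)\in H^*(A)\otimes\delta H^*(A).
$$
Non-degeneracy forces $\delta H^*(A)=H^*(A)$. In a finite-dimensional algebra this makes $\delta$ invertible.
\end{proof}

\subsection{Proof of Theorem \ref{ThmTorus}}
Apply (W3) with $K=L_p$, and with $\mathcal S$ having the single object $L_p$. Then $\mathcal L\otimes\mathcal R$ is the outer bimodule $A_p\otimes A_p$. So the coproduct is a class $\Delta\in H^*(A_p^!)$, and $\CO^0_{L_p}\circ\OC=\pm\Delta_*$.

The tensor $\Delta(1)$ counts Floer solutions on a disc with two outputs. Because $L$ is closed, the disc with two inputs defines a pairing on $HF^*(L_p,L_p)$. Gluing the two discs along one end gives a continuation map, which is an isomorphism. So $\Delta(1)$ is non-degenerate; this is the usual proof of Poincar\'e duality for Floer cohomology.

By Lemma \ref{LemAlg}, there is a class $\sigma=\OC(b)$ such that $\CO^0_{L_p}(\sigma)$ is invertible. By (W1) and (M3), the image of $\HH_*(A_p)$ under $\OC$ is a finite-dimensional ideal of $SH^*(E)$, contained in $SH^*(E)_\lambda$. It contains all positive powers of $\sigma$, so $\sigma$ is algebraic over $\Lambda$. Thus there is an idempotent $e_p$, given by a polynomial in $\sigma$ without constant term, with $e_p\sigma^N=\sigma^N$ for large $N$. It lies in the image of $\OC$. Applying $\CO^0_{L_p}$ to the last identity gives $\CO^0_{L_p}(e_p)=1_{L_p}$.

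Claim (1) now follows from (W3). For (2), the module $\mathcal L$ is acyclic. By the length filtration so is $\mathcal R\otimes_{\mathcal S}\mathcal L$, and then $\CO^0_K\circ\OC=0$ by (W3). \qed

\section{Applications}\label{SecToric}

\subsection{Conical toric manifolds}\label{SubConical}
Normalize the symplectic form so that $[\omega]=c_1(TE)$, and translate the moment polyhedron so that it is
$$
\mathcal{P}=\{y\in\R^n:\langle y,e_i\rangle\geq-1\textrm{ for all }i\},
$$
with one primitive inward normal $e_i$ for each facet. We assume that $\mathcal P$ is an unbounded Delzant polyhedron with a vertex. It is \emph{conical} if, outside a compact set, it agrees with a cone whose apex is some point $y_0$. The hyperplanes of all unbounded facets then contain $y_0$.

Dilation about $y_0$ is a Liouville flow on the end of $E$, so $E$ is convex. For an integral vector $v$ in the interior of the dual cone, $R=\langle y-y_0,v\rangle$ is a radial coordinate, and its Reeb flow is a circle action inside the torus. For a toric negative line bundle in the coordinates of \cite[Sec.12.2]{RS}, one can take $y_0=(0,\ldots,0,-1/k)$.

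The fibre $L$ over $0$ is monotone. Its disc potential is
$$W=t\sum_iz^{e_i},$$
by \cite{ChoOh} and \cite[Sec.12.1]{RS}. We also need the isomorphism of finite-dimensional algebras
\begin{equation}\label{EqJac}
SH^*(E)\cong\mathrm{Jac}(W)=\Lambda[z_1^{\pm1},\ldots,z_n^{\pm1}]/(\partial_{z_1}W,\ldots,\partial_{z_n}W).
\end{equation}
It is due to Ritter \cite{R16} for a class containing the negative line bundles, and to Ritter--\v{Z}ivanovi\'c \cite{RZ} for all Fano semiprojective toric manifolds. The latter use Hamiltonians which at infinity are linear in the moment map of a contracting circle action. For the action generated by $R$, these are the usual linear Hamiltonians.

By \eqref{EqJac}, $W$ has finitely many critical points. They have complex coordinates, since $W/t$ has complex coefficients. Also $SH^*(E)$ is a product of local algebras, one for each critical point.

\subsection{Existence of critical points}
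In this subsection $t=1$.

\begin{proposition}\label{PropCrit}
If $E$ is conical toric and $E\neq\C^n$, then $W:(\C^*)^n\to\C$ has a non-zero critical value.
\end{proposition}
\begin{proof}
For $c\neq0$, the Newton polytope of $W-c$ is the convex hull $Q$ of $0$ and the $e_i$. We claim that the exponents lying on any proper face of $Q$ are affinely independent. Suppose the face is where the linear function $\xi\neq0$ attains its minimum on $Q$.

If the minimum is negative, rescale it to be $-1$. Then $\xi\in\mathcal P$, and the exponents on the face are the normals to the facets through $\xi$. These are linearly independent by the Delzant condition.

If the minimum is zero, then $\xi$ is a recession direction of $\mathcal P$. The exponents on the face are $0$ and the $e_i$ with $\langle\xi,e_i\rangle=0$. The facets with these normals are unbounded, so they all contain the point $y_0+a\xi\in\mathcal P$ for large $a$. Again their normals are linearly independent. This proves the claim.

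Now suppose that $W$ has no non-zero critical value. Then for $c\neq0$ the hypersurface $W^{-1}(c)$ is smooth and, by the claim, non-degenerate along every face of $Q$. By \cite{Khovanskii}, its Euler characteristic is $(-1)^{n-1}n!\,\mathrm{Vol}(Q)$, which is independent of $c$. Put $\Gamma=\{W\neq0\}\subset(\C^*)^n$. The map $W:\Gamma\to\C^*$ is a locally trivial fibration outside finitely many values, and $\chi(\C^*)=0$. Additivity of the Euler characteristic gives
$$\chi(\Gamma)=0.$$

On the other hand, $z\mapsto(z,W(z))$ embeds $\Gamma$ as a smooth closed subvariety of $(\C^*)^{n+1}$. By Huh's theorem \cite[Theorem 1]{Huh}, for general exponents $(a,a_0)$ the function $z^aW^{a_0}$ has exactly $(-1)^n\chi(\Gamma)$ critical points on $\Gamma$. These are the preimages of $-a/a_0$ under
$$
\Phi:\Gamma\to\C^n,\qquad\Phi=\Big(\frac{z_1\partial_{z_1}W}{W},\ldots,\frac{z_n\partial_{z_n}W}{W}\Big).
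$$
So $\Phi$ is not dominant. Its derivative at $(1,\ldots,1)$ is the covariance matrix of the uniform distribution on the $e_i$, and this must then be singular. Hence there are $v\neq0$ and $v_0$ with $\langle v,e_i\rangle=v_0$ for all $i$.

The $e_i$ span $\R^n$, so $v_0\neq0$. The point $-v/v_0$ then lies on every facet of $\mathcal P$. By the Delzant condition $\mathcal P$ is an orthant, so $E=\C^n$.
\end{proof}

\subsection{Proof of Theorem \ref{ThmToric}}
Each critical point $p$ is isolated, so Theorem \ref{ThmTorus} gives an idempotent $e_p\in SH^*(E)_{W(p)}$. We first check that
\begin{equation}\label{EqOrth}
\CO^0_{L_p}(e_{p'})=0\qquad\textrm{for }p'\neq p.
\end{equation}
If $W(p)\neq W(p')$, this is (W1). Otherwise $HF^*(L_{p'},L_p)$ is defined. It is computed by the Oh spectral sequence, which starts from the cohomology of a torus with coefficients in a non-trivial rank one local system. That cohomology vanishes, so \eqref{EqOrth} follows from Theorem \ref{ThmTorus}(2).

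For each $p$, choose a primitive idempotent $f_p\in SH^*(E)$ with $\CO^0_{L_p}(f_p)\neq0$. The product of $f_p$ with any idempotent is $0$ or $f_p$. Applying $\CO^0_{L_p}$ and using \eqref{EqOrth} shows that $f_pe_p=f_p$, and that $f_pe_{p'}=0$ for $p'\neq p$. So the $f_p$ are distinct. By \eqref{EqJac} there are exactly as many primitive idempotents as critical points. Therefore $e_p=f_p$ for all $p$, and
$$
\boxed{\textstyle\sum_{p\in\mathrm{Crit}(W)}e_p=1\in SH^*(E)}
$$

\emph{Proof of} (1). Let $K$ be an object of $\cW_\lambda(E)$, and let $e_\lambda$ be the sum of the $e_p$ with $W(p)=\lambda$. By (W1), $\CO^0_K(e_\lambda)=\CO^0_K(1)=1_K$. The class $e_\lambda$ is in the image of $\OC$ on the subcategory formed by those $L_p$. By (W3), they split-generate $K$. (If there is no such $p$, then $1_K=0$.) The $L_p$ are mutually orthogonal, so the description of $D^\pi\cW_\lambda(E)$ follows from (M1).

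\emph{Proof of} (2). By (1), Morita invariance and (M3), both $\HH_*(\cW_\lambda(E))$ and $\HH^*(\cW_\lambda(E))$ have dimension $d_\lambda$, the sum of the Milnor numbers of the critical points with value $\lambda$. The image of $\OC$ is an ideal containing the unit $e_\lambda$ of $SH^*(E)_\lambda$. So $\OC$ is onto, and $\dim SH^*(E)_\lambda\leq d_\lambda$. Summing over $\lambda$ and comparing with \eqref{EqJac} shows that equality holds for each $\lambda$. Thus $\OC$ is an isomorphism.

Write $e_\lambda=\OC(b)$. If $a\in SH^*(E)_\lambda$ and $\CO(a)=0$, then
$$a=a\cdot\OC(b)=\OC(\CO(a)\cap b)=0.$$
So $\CO$ is injective, and by dimension it is an isomorphism.

\emph{Proof of} (3). Proposition \ref{PropCrit} gives a critical point $p$ with $W(p)\neq0$. By (M1) and (W2), $HW^*(L_p,L_p)\cong HF^*(L_p,L_p)\neq0$. So $L$ is non-displaceable and $\cW(E)$ is non-trivial. Finally $e_p\neq0$, so $SH^*(E)\neq0$. \qed

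\end{document}
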